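\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{eg}[thm]{Example}
\newcommand{\qed}{\hfill\rule{7pt}{7pt}\medskip}
\newcommand{\A}{{\mathbf A}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\Sw}{{\rm Sw}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}

\begin{document}

\title{The conductor and the number of variables\\
of an $\ell$-adic \'etale sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a smooth $\ell$-adic sheaf on the complement of a hypersurface
of degree $\delta$ in an affine space of characteristic $p>0$. Let $S$ be
the sum of its Swan conductors on a general line. We show that the sheaf
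comes generically from a variety of dimension at most $\delta+S$. We then
show that it is everywhere a pull-back by boundedly many polynomials of
bounded degree. The bounds are independent of $\ell$ and of the dimension
of the space, and the wild ramification is arbitrary. This analogue of the
theorem of Ananyan and Hochster forces the characteristic classes of the
sheaf to have, in a long range of codimensions, the form of those of a
complete intersection.
\end{abstract}

Let $k$ be an algebraically closed field of characteristic $p>0$, let
$U\subset\A^n$ be the complement of a reduced hypersurface of degree
$\delta\ge0$, and let $\F$ be a smooth $\ell$-adic sheaf of rank $r$ on
$U$. On a general line $L$, the Grothendieck-Ogg-Shafarevich formula reads
$$\chi_c(U\cap L,\F)=r(1-\delta)-S,$$
where $S$ is the sum of the Swan conductors, the one at infinity included.
The integers $\delta$ and $S$ record only the ramification in codimension
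one. We ask how much of $\F$ they control when $n$ is large.

Abbes and Saito \cite{AS} refined the Euler characteristic to a class
$C(j_!\F)$, and expressed this class through the Swan divisor when $\F$ has
rank one and is clean. For a general sheaf there are contributions from
every codimension. They are recorded by the singular support of Beilinson
\cite{Be} and the characteristic cycle of Saito \cite{S3}, and the latter
computes $C(j_!\F)$ by \cite{YZ}, \cite{SXY}. In a fixed dimension, rank
and ramification are known to control much more. Bounding them gives
Deligne's finiteness theorem over a finite field \cite{EK} and the bounds
of Hu and Teyssier for Betti numbers \cite{HT}. The results below are of a
different kind: they describe the sheaf itself, and they do not involve
$n$.

The first result, Theorem \ref{thmdim}, says that {\it on a dense open
subset, $\F$ is the pull-back of a smooth sheaf on a variety of dimension
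at most $\delta+S$.} This bound is also independent of $r$, $p$ and $\ell$.
It is attained for $S=0$, and its linear growth in $S$ cannot be improved.

The second result, Theorem \ref{thmpoly}, says that {\it $\F$ is isomorphic
on the whole of $U$ to $f^*\G$, where $f\colon\A^n\to\A^m$ is a flat
polynomial map, and $m$ and the degree of $f$ are bounded in terms of
$p,r,\delta,S$.} Moreover, for any function $\eta$ given in advance, we may
require the fibers of $f$ to be smooth in codimension $\eta(m)$, the bound
on $m$ then depending on $\eta$ as well. For a finite set of polynomials in
place of a sheaf, this is the theorem by which Ananyan and Hochster
\cite{AH} proved Stillman's conjecture. A sheaf is not presented by
polynomials, and its monodromy group may be arbitrarily large. The work
consists in producing polynomials from its ramification.

As consequences, $\F$ and $\G$ have the same cohomology in degrees less
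than $\eta(m)$, and the singular support of $j_!\F$ has no component whose
base has codimension between $m+2$ and $\eta(m)$. Up to codimension
$\eta(m)$, the characteristic classes of $j_!\F$ are the coefficients of a
rational function whose denominator is given by the degrees of the
components of $f$ (Corollaries \ref{corcoh} and \ref{corcc}).

The proofs rest on the following observation: {\it a local Galois
representation with Swan conductor $S$ depends on at most $S$ parameters.}
We restrict $\F$ to the lines through a point of $U$. Up to discrete data,
the restriction to a line is determined by the $\delta$ punctures and by
the local representations. So it depends on at most $\delta+S$ parameters.
The common point of the lines rigidifies the family, and this makes $\F$
itself descend. Two lines have the same parameters exactly when a certain
combination of Euler characteristics vanishes. Hence the degrees of the
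parameters can be read off on linear subspaces of bounded dimension, where
\cite{HT} and the quantitative sheaf theory of Sawin, Forey, Fres\'an and
Kowalski \cite{QST} apply.

Several ideas are borrowed. The induction with Laumon's local Fourier
transform in Section 1 is the one Henniart \cite{He} used to count
representations of local Weil groups. That wild coverings of a curve are
determined up to finite ambiguity by local data appears in the work of
Fried-M\'ezard \cite{FM} and Pries \cite{Pr}. Restriction to the lines
through a point is classical for vector bundles, as in the Babylonian tower
theorem of Barth and Van de Ven \cite{BV}. Erman, Sam and Snowden
\cite{ESS} used \cite{AH} to show that smooth varieties of bounded degree
and large dimension are complete intersections, and this is the model for
Section 5.

The results have limits. The bounds in the second theorem are not explicit,
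and we do not know whether they can be made independent of $p$. We control
the characteristic classes only up to codimension $\eta(m)$. In particular
we do not obtain a formula for $C(j_!\F)$ itself in terms of ramification
groups when $\F$ is not clean.

Section 1 treats local representations and Section 2 sheaves on curves. The
bound on the dimension is proved in Section 3 and the bound on the degrees
in Section 4. Section 5 contains the construction of $f$ and the
applications.

\bigskip
\noindent{\bf\Large Notation}
\smallskip

We fix a prime $\ell\ne p$. Sheaves and representations have coefficients
in $\Ql$ or $\Fl$ in Sections 1--3, and in $\Ql$ in Sections 4 and 5.
Representations are continuous, finite dimensional and defined over a
finite extension of ${\mathbb Q}_\ell$ or ${\mathbb F}_\ell$. The absolute
Galois group of a field $K$ is denoted by $G_K$. The letters
$\Omega,\Omega_0,\Omega_1$ stand for algebraically closed fields of
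characteristic $p$. If a sheaf $\G$ is given as the extension by zero of a
smooth sheaf, $\G^\vee$ is the extension by zero of the dual. The degree of
a rational function on $\A^n$ is the larger of the degrees of its numerator
and denominator.

\section{Fields of definition of local representations.}

\subsection{Review on slopes and the local Fourier transform}

Put $I=I_\Omega=G_{\Omega((t))}$. Let $P\subset I$ be the wild inertia
subgroup and $(I^u)$ the filtration in the upper numbering. On a
representation $V$ of $I$, the group $P$ acts through a finite $p$-group,
hence semisimply, and
\begin{equation}
\Sw(V)=\int_0^\infty(\dim V-\dim V^{I^u})\,du.\label{eqsw}
\end{equation}
If $V$ is irreducible, it has a single slope $\Sw(V)/\dim V$.

Let $\Omega_0\subset\Omega$. A finite Galois extension of $\Omega_0((t))$
is totally ramified, and keeps its degree and its ramification groups over
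$\Omega((t))$. So $I_\Omega\to I_{\Omega_0}$ is surjective and respects
slopes. It is bijective on the tame quotients, so its kernel lies in $P$.
We say that $V$ is {\it defined over} $\Omega_0$ if this kernel acts
trivially. The condition depends only on $V|_P$. In particular, it can be
checked on the Jordan-H\"older factors of $V$.

We need two known results.

\medskip
\noindent{\bf (A)} (\cite{S1} Theorem 1.24 and Corollary 1.25, \cite{aml}.)
For a rational number $u>0$, the group $I^u/I^{u+}$ is abelian and killed
by $p$. The refined Swan conductor is an $I$-equivariant injection of its
character group into a line over $\Omega$. On this line, $I$ acts by a tame
character whose order is the prime-to-$p$ part of the denominator of $u$.
For the restriction of a character of $I$ of conductor $u$, it agrees with
the refined Swan conductor of Kato \cite{Ka}.

\medskip
\noindent{\bf (B)} (\cite{La} Th\'eor\`eme 2.4.3.) The local Fourier
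transform $\Phi={\cal F}^{(0,\infty')}$ is an equivalence from the category
of $\Ql$-representations of $I$ to the subcategory of those with slopes
$<1$. We have
$$\dim\Phi V=\dim V+\Sw(V),\qquad \Sw(\Phi V)=\Sw(V).$$
As $\Phi$ is defined by vanishing cycles, it commutes with inflation along
$I_\Omega\to I_{\Omega_0}$ (\cite{TF} Proposition 3.7).

\begin{lm}\label{lmslope}
Let $V$ be an irreducible representation of $I$ of slope $u>0$.

1. Let $m$ be the prime-to-$p$ part of the denominator of $u$. Then $V$ is
induced from an irreducible representation $W$ of $G_{\Omega((t^{1/m}))}$,
and $\Sw(W)=\Sw(V)$.

2. If $u$ is an integer, there are $a\in\Omega$ and a character $\chi$ of
$I$, defined over the algebraic closure of ${\mathbb F}_p(a)$, such that
$\Sw(V\otimes\chi^{-1})<\Sw(V)$.
\end{lm}

{\it Proof.}
The restriction of $V$ to $I^u$ is a sum of non-trivial characters of
$I^u/I^{u+}$. By (A), the stabilizer of each of them is
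$G_{\Omega((t^{1/m}))}$. Clifford's theorem gives $W$. Induction from a
tame totally ramified extension preserves the Swan conductor. This proves
1.

If $u$ is an integer, then $m=1$ and $I^u$ acts on $V$ by a single
character $\theta$. Write $u=p^jb$ with $p\nmid b$. For $a\ne0$, the Witt
vector $(at^{-b},0,\ldots,0)$ of length $j+1$ defines a character $\chi$ of
conductor $u$, with refined Swan conductor $\pm ba^{p^j}t^{-u}\,d\log t$.
By (A), we may choose $a$ so that $\chi|_{I^u}=\theta$. Then $I^u$ acts
trivially on $V\otimes\chi^{-1}$, which therefore has slope $<u$.
\qed

\subsection{The Swan conductor as a number of parameters}

\begin{pr}\label{prloc}
Every representation $V$ of $I_\Omega$ is defined over an algebraically
closed subfield of $\Omega$ of transcendence degree at most $\Sw(V)$ over
${\mathbb F}_p$.
\end{pr}

{\it Proof.}
Since $\Sw$ is additive, we may assume that $V$ is irreducible. An
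irreducible $\Fl$-representation of $I$ has finite solvable image. By the
Fong-Swan theorem (\cite{Se} \S16.3) it lifts to $\Ql$, and the lifting has
the same Swan conductor and the same kernel on $P$. So we may assume that
the coefficient field is $\Ql$.

Put $S=\Sw(V)$, $r=\dim V$ and $u=S/r$. We use induction on $(S,r)$ in the
lexicographic order. If $S=0$, then $P$ acts trivially and $V$ is defined
over $\overline{\mathbb F}_p$. Assume $S>0$.

If $u$ is an integer, take $a$ and $\chi$ as in Lemma \ref{lmslope}.2. By
induction, $V\otimes\chi^{-1}$ is defined over a field of transcendence
degree $\le S-1$. It suffices to adjoin $a$ and take the algebraic closure.

If the denominator of $u$ has a prime factor different from $p$, then $V$
is induced from a representation $W$ as in Lemma \ref{lmslope}.1, with
$\dim W<r$. By induction, $W$ is defined over a field $\Omega_0$ of
transcendence degree $\le S$. The kernel of $I_\Omega\to I_{\Omega_0}$ is
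normal in $I_\Omega$ and acts trivially on $W$. So it acts trivially on
$V$.

It remains to treat the case where $r/g$ is a power of $p$ greater than
$1$, for $g=\gcd(r,S)$. Then $S/g$ and $(r+S)/g$ are prime to $p$. By (B),
$\Phi V$ is irreducible of slope $S/(r+S)$, and this slope has denominator
$(r+S)/g$. By Lemma \ref{lmslope}.1, $\Phi V$ is induced from an
irreducible representation of dimension $g<r$ and conductor $S$. As in the
preceding case, $\Phi V$ is defined over a field $\Omega_0$ of
transcendence degree $\le S$. By (B) over $\Omega_0$, it is the inflation
of $\Phi V_0$ for a representation $V_0$ of $I_{\Omega_0}$. By (B) over
$\Omega$, the representation $V$ is the inflation of $V_0$.
\qed

\section{Sheaves on a curve.}

\subsection{From local to global fields of definition}

\begin{pr}\label{prcurve}
Let $\Omega_0\subset\Omega$, let $C_0$ be a smooth connected curve over
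$\Omega_0$, and let $\G$ be a smooth sheaf on $C=C_0\otimes\Omega$. Assume
that the local representation of $\G$ at each point at infinity is defined
over $\Omega_0$, with respect to a local parameter coming from $C_0$. Then
$\G$ is the pull-back of a smooth sheaf on $C_0$.
\end{pr}

{\it Proof.}
Each local representation becomes tame on a finite Galois extension of the
corresponding local field of $C_0$. By Krasner's lemma, there is a finite
Galois extension of the function field of $C_0$ whose completions contain
these extensions. It defines a connected \'etale covering $B'_0\to B_0$ of
a dense open subset $B_0\subset C_0$. Let $B'\to B$ be the base change to
$\Omega$. The pull-back of $\G$ to $B'$ is tame.

The map of tame fundamental groups $\pi_1^t(B')\to\pi_1^t(B'_0)$ is an
isomorphism (\cite{SGA1} XIII; see also \cite{Lan}). Hence the kernel of
$\pi_1(B')\to\pi_1(B'_0)$ acts trivially on $\G$. This group is also the
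kernel of the surjection $\pi_1(B)\to\pi_1(B_0)$. So $\G|_B$ comes from a
smooth sheaf on $B_0$. That sheaf is unramified on $C_0$, because the maps
of inertia groups are surjective.
\qed

\begin{cor}\label{corcurve}
Let $\Omega_1\subset\Omega$, let $C_1$ be a smooth connected curve over
$\Omega_1$, and let $\G$ be a smooth sheaf on $C_1\otimes\Omega$ whose Swan
conductors have sum $S$. Then $\G$ comes from $C_1\otimes\Omega_0$, for an
intermediate field $\Omega_0$ of transcendence degree at most $S$ over
$\Omega_1$.
\end{cor}

{\it Proof.}
Apply Proposition \ref{prloc} at each point at infinity, and then
Proposition \ref{prcurve}.
\qed

\subsection{A criterion by Euler characteristics}

Let $\G$ and $\G'$ be the extensions by zero to $\A^1_\Omega$ of smooth
sheaves of the same rank $r\ge1$ on the complements of finite sets $A$ and
$A'$. We put
$$\Delta(\G,\G')=\chi_c(\A^1,\G\otimes\G^\vee)
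+\chi_c(\A^1,\G'\otimes\G'^\vee)-2\chi_c(\A^1,\G\otimes\G'^\vee).$$

\begin{lm}\label{lmdelta}
We have $\Delta(\G,\G')=0$ if and only if $A=A'$ and, at every point of
$\PP^1$, the representations of the wild inertia group attached to $\G$ and
$\G'$ are isomorphic.
\end{lm}

{\it Proof.}
Let $a\in\PP^1(\Omega)$ and $u>0$, and let $\sigma$ be an irreducible
representation of the ramification group $I_a^u$. Write $m_\sigma$ and
$m'_\sigma$ for its multiplicities in the local representations of $\G$ and
$\G'$. The invariants of $I_a^u$ in the local representation of
$\G\otimes\G'^\vee$ have dimension $\sum_\sigma m_\sigma m'_\sigma$. The
Grothendieck-Ogg-Shafarevich formula and (\ref{eqsw}) give
$$\Delta(\G,\G')=r^2\bigl(2|A\cup A'|-|A|-|A'|\bigr)
+\sum_a\int_0^\infty\sum_\sigma(m_\sigma-m'_\sigma)^2\,du.$$
All terms are non-negative. For small $u>0$, the group $I_a^u$ and the wild
inertia group have the same image in the direct sum of the two local
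representations. The lemma follows.
\qed

\section{Conductor and number of variables.}

From now on, $h\in k[x_1,\ldots,x_n]$ is a non-zero squarefree polynomial
of degree $\delta$, the open subset $U\subset\A^n$ is defined by $h\ne0$,
and $\F$ is a smooth sheaf of rank $r\ge1$ on $U$. We extend $\F$ by zero
to $\A^n$ without changing the notation. The sum of the Swan conductors of
$\F$ on the geometric generic line is denoted by $S$.

\subsection{The lines through a point}

The number of zeros of $h$ on the line $t\mapsto o+tx$ and the Euler
characteristic of $\F$ on this line are constructible functions of $(o,x)$.
So for a general point $o\in U(k)$, the geometric generic line through $o$
has total Swan conductor $S$. We fix such a point and take it as the
origin.

For an algebraically closed extension $\Omega$ of $k$ and
$x\in\A^n(\Omega)$, let $\F_x$ be the pull-back of $\F$ to $\A^1_\Omega$ by
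$t\mapsto tx$. Since $h(0)\ne0$, it is the extension by zero of a smooth
sheaf on the complement of a finite set, of cardinality at most $\delta$.
We put
$$x\sim x'\quad\Longleftrightarrow\quad\Delta(\F_x,\F_{x'})=0.$$
By Lemma \ref{lmdelta}, this is an equivalence relation.

Let $\mu_1,\mu_2\colon\A^n\times\A^n\times\A^1\to\A^n$ send $(x,x',t)$ to
$tx$ and $tx'$, and let ${\rm pr}$ be the projection to $\A^n\times\A^n$.
By the proper base change theorem, $\Delta(\F_x,\F_{x'})$ is the Euler
characteristic of the stalk at $(x,x')$ of the constructible complex
\begin{equation}
{\cal K}={\cal K}_{11}\oplus{\cal K}_{22}\oplus{\cal K}_{12}[1]^{\oplus2},
\qquad
{\cal K}_{ij}=R{\rm pr}_!(\mu_i^*\F\otimes\mu_j^*\F^\vee).\label{eqK}
\end{equation}
Thus $\sim$ is given by a constructible subset of $\A^n\times\A^n$.

A constructible equivalence relation has a constructible quotient, by the
elimination of imaginaries in algebraically closed fields \cite{Po}. That
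is, there is a map $q\colon\A^n\to\A^N$, given by $k$-morphisms on the
pieces of a finite partition into locally closed subsets, such that
\begin{equation}
x\sim x'\quad\Longleftrightarrow\quad q(x)=q(x')\label{eqq}
\end{equation}
for points with values in any $\Omega\supset k$. (The $p$-th roots which
may occur in a definable map are removed by composing with a power of
Frobenius.)

Let $K=k(x_1,\ldots,x_n)$. For the rest of the paper, $\Omega$ is an
algebraic closure of $K$ and $\xi\in\A^n(K)$ is the generic point. Let $E$
be the algebraic closure of $k(q(\xi))$ in $K$, and let $\overline E$ be
its algebraic closure in $\Omega$.

\begin{pr}\label{prE}
1. The transcendence degree of $E$ over $k$ is at most $\delta+S$.

2. The sheaf $\F_\xi$ on $\A^1_\Omega$ comes from $\A^1_{\overline E}$.
\end{pr}

{\it Proof.}
1. Let $\Omega_1\subset\Omega$ be the algebraic closure of the field
generated over $k$ by the roots of $h(t\xi)$. By Corollary \ref{corcurve},
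$\F_\xi$ comes from $\A^1_{\Omega_0}$, for a field
$\Omega_0\supset\Omega_1$ of transcendence degree $\le\delta+S$ over $k$.
Let $\tau$ be an automorphism of $\Omega$ over $\Omega_0$. As $\F$ is
defined over $k$, the sheaf $\F_{\tau\xi}$ is the base change of $\F_\xi$
by $\tau$. Hence it is isomorphic to $\F_\xi$, and (\ref{eqq}) gives
$\tau q(\xi)=q(\tau\xi)=q(\xi)$. The fixed field of
${\rm Aut}(\Omega/\Omega_0)$ is $\Omega_0$. So $E\subset\Omega_0$.

2. The set $q^{-1}(q(\xi))$ is non-empty, constructible and defined over
$\overline E$. So it contains a point $y\in\A^n(\overline E)$. The sheaf
$\F_y$ comes from $\A^1_{\overline E}$. By Lemma \ref{lmdelta}, $\F_\xi$
has the same punctures as $\F_y$ and the same representations of the wild
inertia groups. Its local representations are therefore defined over
$\overline E$, and Proposition \ref{prcurve} applies.
\qed

\subsection{Descent of the sheaf}

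\begin{thm}\label{thmdim}
The representation $\rho$ of $G_K$ attached to $\F$ factors through the
surjection $G_K\to G_E$. There exist a dense open subset $U'\subset U$, a
dominant morphism $\varphi\colon U'\to V$ to a smooth variety with
$$\dim V\le\delta+S,$$
and a smooth sheaf $\G$ on $V$ such that $\F|_{U'}\simeq\varphi^*\G$.
\end{thm}

{\it Proof.}
The map $G_K\to G_E$ is surjective because $E$ is algebraically closed in
$K$. Its kernel is $G_{K'}$, where $K'=K\overline E\subset\Omega$.

By Proposition \ref{prE}.2, the complement of the punctures of $\F_\xi$
comes from an open subset $C\subset\A^1_{\overline E}$, and $\F_\xi$ comes
from a smooth sheaf $\G_0$ on $C$. The points $0$ and $1$ belong to $C$,
since the origin and $\xi$ belong to $U$. On $C_{K'}$ we have two smooth
sheaves: the pull-back ${\cal H}$ of $\F$ by $t\mapsto t\xi$, and the
pull-back ${\cal H}_0$ of $\G_0$.

The section $t=0$ gives a decomposition
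$$\pi_1(C_{K'},0)=\pi_1(C_\Omega,0)\rtimes G_{K'}.$$
The representations attached to ${\cal H}$ and ${\cal H}_0$ are isomorphic
on the first factor. Both are trivial on the second, since the section
$t=0$ maps to a $k$-point of $U$ and to an $\overline E$-point of $C$.
Hence ${\cal H}\simeq{\cal H}_0$. Now restrict to the section $t=1$. There
${\cal H}$ gives $\rho|_{G_{K'}}$, while ${\cal H}_0$ is constant. So
$\rho$ comes from a representation $\rho_E$ of $G_E$.

Choose a smooth variety $V$ with function field $E$ and a morphism
$\varphi\colon U'\to V$ inducing $E\subset K$. The generic fiber of
$\varphi$ is normal, so $\F$ is the pull-back of $\rho_E$ on the whole of
it. Take a closed point of this fiber. After shrinking $V$ and $U'$, it
extends to a $V$-morphism $V'\to U'$, where $V'$ is normal and $V'\to V$ is
the composition of a finite radicial surjection and a finite \'etale
covering. Then $\rho_E$ is unramified on $V'$, hence on $V$. It defines the
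sheaf $\G$.
\qed

\begin{cor}\label{corlarge}
If $\F$ is non-constant on the normalization of every integral curve in
$U$, then $n\le\delta+S$.
\end{cor}

{\it Proof.}
Otherwise a fiber of $\varphi$ contains a curve.
\qed

\begin{eg}
{\rm Let ${\cal L}$ be a tame $\Ql$-sheaf of rank one and infinite order on
${\mathbf G}_m$. The sheaf $\bigoplus_i{\rm pr}_i^*{\cal L}$ on
${\mathbf G}_m^n$ satisfies the hypothesis of Corollary \ref{corlarge},
with $\delta=n$ and $S=0$. So the bound is attained. Let ${\cal M}$ be the
direct image of ${\cal L}$ by the finite \'etale map
$x+x^{-p}\colon{\mathbf G}_m\to\A^1$. Its Euler characteristic is $0$, so
its Swan conductor equals its rank $p+1$. The sheaf
$\bigoplus_i{\rm pr}_i^*{\cal M}$ on $\A^n$ satisfies the same hypothesis,
with $\delta=0$ and $S=(p+1)n$. So no bound sublinear in $S$ is possible.}
\end{eg}

\section{Degrees of the parameters.}

In this section a quantity is called {\it bounded} if it has an upper bound
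depending only on $p,r,\delta$ and $S$. Such a bound is thus independent of
$n$, $k$ and $\ell$. A constructible subset of an affine space of bounded
dimension is called bounded if it is a Boolean combination of boundedly
many hypersurfaces of bounded degree. By elimination theory, linear images,
closures and irreducible components of bounded sets are bounded. A closed
subset is bounded if and only if the sum of the degrees of its components
is bounded.

\subsection{Review on complexity}

Let ${\cal A}$ be a constructible complex on a locally closed subset of
$\A^w$, extended by zero. Its complexity is
$$c({\cal A})=\max_{0\le j\le w}\ \sum_i\dim H^i_c(L_j,{\cal A}),$$
where $L_j$ is the geometric generic affine subspace of dimension $j$
(\cite{QST} Definition 6.3). A direct summand of ${\cal A}$ has complexity
at most $c({\cal A})$. We use the following four results.

\medskip
\noindent{\bf (C)} (\cite{QST} Theorem 6.8 and Proposition 6.21.) On
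bounded locally closed sets, boundedness of the complexity is preserved by
tensor products, and by $f^*$ and $Rf_!$ for polynomial maps $f$ of bounded
degree.

\medskip
\noindent{\bf (D)} (\cite{QST} Theorems 6.15 and 6.23.) A complex of
bounded complexity on a bounded irreducible closed set $Z$ has smooth
cohomology sheaves outside a bounded closed subset $Z'\subsetneq Z$.

\medskip
\noindent{\bf (E)} (\cite{HY} Theorem 4.2, \cite{S2} Corollary 3.9.) Let
${\cal M}$ be a smooth sheaf on the complement of a divisor $D\subset\PP^w$.
Let $DT$ be the sum of the components of $D$, each weighted by the total
dimension of ${\cal M}$ along it. If $\gamma$ is a morphism from a smooth
connected projective curve to $\PP^w$, with image not contained in $D$,
then
$$\sum_{y\in\gamma^{-1}(D)}
\bigl({\rm rank}\,{\cal M}+\Sw_y(\gamma^*{\cal M})\bigr)
\le\deg\gamma^*DT.$$
Equality holds for a general line.

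\medskip
\noindent{\bf (F)} (\cite{HT} Theorem 1.1, for the projective space and a
hyperplane.) There is a polynomial $Q_w$ with non-negative coefficients,
independent of $\ell$, such that
$$\sum_i\dim H^i(\A^w,{\cal M})\le Q_w(\lambda)\cdot{\rm rank}\,{\cal M}$$
for every smooth sheaf ${\cal M}$ on $\A^w$. Here $\lambda$ is the largest
logarithmic slope of ${\cal M}$ along the hyperplane at infinity.

\medskip
The slope $\lambda$ is at most the total dimension along that hyperplane.
For a given $p$, the polynomial $Q_w$ may be chosen independently of the
base field. Indeed, each sheaf is defined over a countable algebraically
closed field, and all such fields embed in a single one.

\begin{lm}\label{lmlevel}
Let ${\cal A}$ be a complex of bounded complexity on an affine space of
bounded dimension. The set of points where the stalk of ${\cal A}$ has
Euler characteristic $0$ is bounded.
\end{lm}

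{\it Proof.}
Apply (D) to the whole space. Then apply (C) and (D) to each component of
the resulting closed subset, and so on. This covers the space by boundedly
many bounded irreducible sets $Z\setminus Z'$. On each of them the Euler
characteristic of the stalk is constant.
\qed

\begin{lm}\label{lmcx}
Let $W\subset\A^n$ be a linear subspace of bounded dimension. Then $\F|_W$
and $\F^\vee|_W$ have bounded complexity.
\end{lm}

{\it Proof.}
The sheaves $\F$ and $\F^\vee$ have the same $r,\delta,S$, so we treat
$\F$. Put $w=\dim W$. The polynomial $h_W=h|_W$ is non-zero, as
$h(0)\ne0$. If it is constant, let $\pi$ be the identity of $W=\A^w$.
Otherwise, after scaling $h$ and choosing suitable linear coordinates, we
may assume that $h_W$ is monic in $x_w$. We then define
$$\pi=(x_1,\ldots,x_{w-1},z)\colon U\cap W\to\A^w,
\qquad z=x_w+h_W^{-p}.$$
This map is \'etale because $dz=dx_w$. It is finite of bounded degree
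because $(x_w-z)h_W^p+1=0$ and $h_W^{-p}=z-x_w$. Put
${\cal M}=\pi_*(\F|_{U\cap W})$.

Let $L\subset\A^w$ be a line over an algebraically closed extension of $k$.
The smooth curve $\Gamma=\pi^{-1}(L)$ has bounded degree. So the number of
its components, their genera and the number of its points at infinity are
bounded. The divisor $DT$ of $\F$ on $\PP^n$ has degree $r(\delta+1)+S$, by
the equality in (E). By the inequality in (E), the sum of the Swan
conductors of $\F|_\Gamma$ is bounded. Hence
$\chi_c(L,{\cal M})=\chi_c(\Gamma,\F)$ is bounded in absolute value, and
the Swan conductor of ${\cal M}|_L$ is bounded.

By the equality in (E), the restrictions of ${\cal M}$ and ${\cal M}^\vee$
to any affine subspace have bounded total dimension at infinity. By (F) and
Poincar\'e duality, $c({\cal M})$ is bounded. If we embed $U\cap W$ in
$\A^{w+1}$ by $(x,1/h_W)$, then $\pi$ is a polynomial map of bounded
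degree. Since $\F|_{U\cap W}$ is a direct summand of $\pi^*{\cal M}$, we
conclude by (C).
\qed

\subsection{A transcendence basis of bounded degree}

\begin{thm}\label{thmdeg}
The field $E$ has a transcendence basis over $k$ consisting of at most
$\delta+S$ rational functions of degree at most $d=d(p,r,\delta,S)$.
\end{thm}

{\it Proof.}
Let $e\le\delta+S$ be the transcendence degree of $E$. We may assume $e>0$.

{\it Step 1. Construction of the functions.}
On a dense open subset of $\A^n$, the map $q$ is a morphism whose image has
dimension $e$. Choose a closed point of this open subset at which the fiber
of $q$ has dimension $n-e$. Choose an affine subspace $Y$ of dimension $e$
whose intersection with the fiber has this point as an isolated point. Then
$Y$ dominates the image. So there is a point $y\in Y(\Omega)$ with
$y\sim\xi$.

For any such $y$, the field $k(y)$ contains $k(q(\xi))$ and has
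transcendence degree at most $e$. So its algebraic closure is
$\overline E$. In particular, the constructible set of these points $y$ is
finite, since $q|_Y$ is generically quasi-finite and each $y$ is a generic
point of $Y$. Fix one of them.

Let $z$ be one of the $e$ functions of an affine coordinate system on $Y$.
Let $F\in k[x_1,\ldots,x_n,T]$ be an irreducible polynomial with
$F(\xi,z(y))=0$, and write $F=\sum_{i=0}^ba_iT^i$ with $a_b\ne0$. The
conjugates of $z(y)$ over $K$ are algebraic over $E$. So the ratios
$a_i/a_b$ belong to $E$. When $z$ runs through the coordinates, these
ratios generate a field over which $y$ is algebraic. Hence they include a
transcendence basis of $E$. It remains to bound the degree of $F$.

{\it Step 2. Restriction to a line.}
Let $L\subset\A^n$ be a general affine line, and let $F_L$ be the
restriction of $F$ to $L\times\A^1$. The coefficients $a_i$ keep their
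degrees on $L$. They have no common zero on $L$, since their common zero
locus has codimension at least $2$. So every irreducible factor of $F_L$
has positive degree in $T$.

We claim that $F_L$ is squarefree. As $k$ is perfect and $F$ is
irreducible, $dF\ne0$. So $\partial F\ne0$, where $\partial$ is either
$\partial/\partial T$ or the derivative in the general direction of $L$.
The polynomials $F$ and $\partial F$ are coprime, so their resultant in $T$
is non-zero. It remains non-zero on a general line with this direction.
Hence $F_L$ and $\partial F_L$ have no common factor of positive degree in
$T$, which proves the claim. It is now enough to bound the degree of the
reduced curve $F_L=0$.

{\it Step 3. The bound.}
Consider the constructible set
$$J=\{(x,z(y'))\mid x\in\A^n,\ y'\in Y,\ x\sim y'\}
\subset\A^n\times\A^1.$$
It contains the generic point of the hypersurface $F=0$, and its fiber over
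$\xi$ is finite. So over a dense open subset of $\A^n$, the fibers of $J$
are finite and contain all the roots of $F$. The general line $L$ meets
this open subset. Thus every component of the curve $F_L=0$ is a component
of the closure of $J_L=J\cap(L\times\A^1)$.

Let $W$ be the linear span of $L$ and $Y$. We have $\dim W\le e+3$. The
restriction to $W\times W$ of the complex ${\cal K}$ of (\ref{eqK}) is
obtained from $\F|_W$ by the same formula. By Lemma \ref{lmcx} and (C), it
has bounded complexity. By Lemma \ref{lmlevel}, the relation $\sim$ on $W$
is a bounded set. Hence $J_L$ is bounded, and so is the curve $F_L=0$.
\qed

\section{Polynomial models and characteristic classes.}

\subsection{Construction of a polynomial model}

We recall Theorem A of \cite{AH} in the form we need.

\medskip
\noindent{\bf (G)} Given integers $\eta\ge1$ and $m_1,\ldots,m_d\ge0$,
there is an integer $A$, independent of $k$ and $n$, with the following
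property. Let $M=M_1\oplus\cdots\oplus M_d$ be a graded subspace of
$k[x_1,\ldots,x_n]$ with $\dim M_i=m_i$. Suppose that no non-zero
homogeneous element of $M$ is a sum of at most $A$ products of two forms of
positive degree. Then a homogeneous basis of $M$ is a regular sequence, and
the quotient by the ideal it generates is regular in codimension $\le\eta$.

\begin{thm}\label{thmpoly}
Fix $p,r,\delta,S$. There is an integer $d$, and for each function
$\eta\colon{\mathbb N}\to{\mathbb N}_{\ge1}$ there is an integer $m_0$,
such that the following holds for all $k$, $\ell$ and $n$.

Let $U\subset\A^n$ be the complement of a reduced hypersurface of degree
$\delta$. Let $\F$ be a smooth $\Ql$-sheaf of rank $r$ on $U$, with total
Swan conductor $S$ on the generic line. Then, after a translation of the
coordinates, there are $m\le m_0$ forms $f_1,\ldots,f_m$ of degrees
$1\le d_i\le d$ such that the map $f=(f_1,\ldots,f_m)\colon\A^n\to\A^m$ has
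the following properties.

1. It is faithfully flat. Each geometric fiber is integral and is smooth
outside a closed subset of codimension $>\eta(m)$.

2. There are an open subset $V\subset\A^m$ and a smooth sheaf $\G$ on $V$
such that
$$U=f^{-1}(V),\qquad\F\simeq f^*\G.$$
\end{thm}

{\it Proof.}
Take $d\ge\delta$ as in Theorem \ref{thmdeg}. Consider $h$ and the
numerators and denominators of the transcendence basis given there. Let $M$
be the span of their homogeneous components of positive degree. Its
dimension is bounded.

We apply (G) to $M$, with the integer $\eta(\dim M)$. If the hypothesis of
(G) fails, we complete the offending form to a homogeneous basis of $M$ and
replace it by its at most $2A$ factors. The algebra generated by $M$ can
only grow. The vector $(m_d,\ldots,m_1)$ decreases in the lexicographic
order, and its new value lies in a finite set determined by the old one. By
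K\"onig's lemma, the process ends with a space of dimension $m\le m_0$,
where $m_0$ depends only on $p,r,\delta,S$ and $\eta$. Let $f_1,\ldots,f_m$
be a homogeneous basis of the final space.

1. Since the $f_i$ are a regular sequence of forms, $k[x]$ is free over
$k[f]$. The ring $k[x]/(f)$ is Cohen-Macaulay and regular in codimension
one, hence normal. Being connected graded, it is a domain. For any
geometric point $a$ of $\A^m$, the coordinate ring of $f^{-1}(a)$, filtered
by degree, has a base change of $k[x]/(f)$ as its graded ring. So it is a
domain too.

Let $Z\subset\A^n$ be the locus where $f$ is not smooth. Consider the set
of points $z\in Z$ at which the fiber of $Z\to\A^m$ has dimension
$\ge n-m-\eta(m)$. It is closed and stable under homotheties. By (G), it
does not contain the origin. So it is empty.

2. By 1, the field $k(f)$ is algebraically closed in $K$. It contains a
transcendence basis of $E$, so it contains $E$. By Theorem \ref{thmdim},
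$\rho$ comes from a representation $\rho'$ of $G_{k(f)}$. Write $h=g\circ f$
and let $V$ be defined by $g\ne0$, so that $U=f^{-1}(V)$. If $v\in V$ is a
point of codimension one, $f$ is smooth at the generic point $v'\in U$ of
$f^{-1}(v)$. So the inertia group at $v'$ surjects onto that at $v$, and
$\rho'$ is unramified at $v$. By purity, $\rho'$ defines a smooth sheaf
$\G$ on $V$. The smooth sheaves $\F$ and $f^*\G$ agree at the generic point
of the normal scheme $U$, hence everywhere.
\qed

\subsection{Cohomology and characteristic classes}

We keep the notation of Theorem \ref{thmpoly} and write $\eta$ for
$\eta(m)$. The non-smooth locus $Z$ of $f$ has codimension $>\eta$ in
$\A^n$.

\begin{cor}\label{corcoh}
The map $f^*\colon H^i(V,\G)\to H^i(U,\F)$ is bijective for $i<\eta$.
\end{cor}

{\it Proof.}
Put $b=n-m$ and $s=b-\eta-1$. If $s<0$, then $f$ is smooth at the origin.
In this case $f$ is linear and the assertion is clear. Assume $s\ge0$.

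Let $X$ be a geometric fiber of $f$. Its closure $\overline X\subset\PP^n$
and the part at infinity $X_\infty\subset\PP^{n-1}$ are complete
intersections of dimensions $b$ and $b-1$. Their singular loci have
dimensions at most $s$ and $s-1$. For a projective complete intersection
$X'$ whose singular locus has dimension at most $\sigma\ge-1$, the
restriction map from the cohomology of the projective space to
$H^j(X',\Ql)$ is bijective for $\dim X'+\sigma+2\le j\le2\dim X'$
\cite{Kz}. The exact sequence of the pair $(\overline X,X_\infty)$ gives
$H^j_c(X,\Ql)=0$ for $2b-\eta<j<2b$.

Since the fibers are integral, it follows that the homotopy fiber of the
trace map $Rf_!\Ql\to\Ql(-b)[-2b]$ lies in degrees $\le2b-\eta$. Hence
$$H^j_c(U,\F^\vee)\to H^{j-2b}_c(V,\G^\vee)(-b)$$
is bijective for $j>2m+2b-\eta=2n-\eta$. We conclude by Poincar\'e duality.
\qed

Let $j\colon U\to\PP^n$ be the open immersion. The characteristic cycle
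$CC(j_!\F)=\sum_am_a[C_a]$ is a combination of the components of the
singular support, which are cones of dimension $n$ in $T^*\PP^n$ (\cite{Be},
\cite{S3}). With the Segre classes of \cite{Fu} \S4.1, we put
$$s(\F)=\sum_am_as(C_a)\in CH^*(\PP^n)={\mathbb Z}[H]/(H^{n+1}).$$
Up to sign conventions, $(1-H)^{n+1}s(\F)$ is the total characteristic
class of \cite{S3}. Its component of dimension $0$ is the intersection of
$CC(j_!\F)$ with the zero section, which computes the class $C(j_!\F)$ of
\cite{AS} by \cite{YZ}, \cite{SXY}.

\begin{cor}\label{corcc}
Put $\nu=\min(\eta,n)$.

1. No component of the singular support of $j_!\F$ has a base of
codimension $c$ with $m+1<c\le\nu$.

2. There is a polynomial $Q\in{\mathbb Z}[H]$ of degree $\le m+1$ such that
$$s(\F)\equiv\frac{Q(H)}{(1-H)\prod_{i=1}^m(1-d_iH)}\pmod{H^{\nu+1}}.$$

3. Let $\chi_a$ be the compactly supported Euler characteristic of $\F$ on
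a general affine subspace of dimension $a$. There is a polynomial
$R\in{\mathbb Z}[T]$ of degree $\le m+1$ such that
$$\sum_{a=0}^\nu\chi_aT^a\equiv
\frac{R(T)}{(1-T)^2\prod_{i=1}^m(1+(d_i-1)T)}\pmod{T^{\nu+1}}.$$
\end{cor}

{\it Proof.}
Define $\tilde f\colon\A^{n+1}\to\A^{m+1}$ by $(x,t)\mapsto(f(x),t)$. Let
$\widetilde\G$ be the extension by zero to $\A^{m+1}$ of the pull-back of
$\G$ by $(y,t)\mapsto(y_i/t^{d_i})_i$. On $\A^{n+1}\setminus\{0\}$, the
pull-back of $j_!\F$ is $\tilde f^*\widetilde\G$.

Let $X\subset\PP^n$ be the complement of the projectivization of
$Z\times\A^1$. The closed subset $\PP^n\setminus X$ has codimension
$>\eta$, so $CH^c(\PP^n)=CH^c(X)$ for $c\le\nu$. On $X$, the Jacobian
matrix of $\tilde f$ makes
$${\cal E}={\cal O}(-1)\oplus\bigoplus_{i=1}^m{\cal O}(-d_i)$$
a subbundle of ${\cal O}(-1)^{n+1}$. The latter bundle also contains
$T^*X$, by the Euler sequence. Singular supports are compatible with smooth
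pull-back (\cite{Be} Theorem 1.4). Hence every $C_a|_X$ is contained in
${\cal E}$.

1. A base of codimension $c\le\nu$ meets $X$. As $C_a$ has dimension $n$
and ${\cal E}$ has rank $m+1$, we get $c\le m+1$.

2. Let $\pi\colon\PP({\cal E}\oplus1)\to X$ be the projective completion of
${\cal E}$, and put $\zeta=c_1({\cal O}(1))$. The closure of $C_a|_X$ has
codimension $m+1$. So its class is $\sum_{i=0}^{m+1}\zeta^i\pi^*\alpha_i$,
with $\alpha_i\in CH^{m+1-i}(X)$. For $i\le m+1$ we have
$\pi_*(\zeta^i/(1-\zeta))=c({\cal E})^{-1}$. Therefore
$c({\cal E})s(C_a)|_X=\sum_i\alpha_i$ has no component of codimension
$>m+1$. We sum over $a$.

3. The projective linear group is transitive on $\PP^n$ and on
$\PP(T^*\PP^n)$. By a dimension count, a general linear subspace $\PP^a$ is
therefore properly transversal to the singular support. The pull-back
formula and the index formula (\cite{S3} Theorems 7.6 and 7.13) show that
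$(-1)^{n-a}\chi_a$ is the coefficient of $H^a$ in $(1-H)^{a+1}s(\F)$. Write
this coefficient as a residue and substitute $H=-T/(1-T)$. We obtain
$$\sum_{a=0}^\nu\chi_aT^a\equiv\frac{(-1)^n}{(1-T)^2}\,
s(\F)\Bigl(\frac{-T}{1-T}\Bigr)\pmod{T^{\nu+1}}.$$
The assertion follows from 2, with $R(T)=(-1)^n(1-T)^{m+1}Q(-T/(1-T))$.
\qed

For instance, for the Artin-Schreier sheaf of a smooth form of degree $d_1$
prime to $p$, one has $\chi_a=(1-d_1)^a$. Corollary \ref{corcc} shows that,
as far as $a=\nu$, the sequence $(\chi_a)$ of an arbitrary sheaf satisfies
a linear recurrence whose characteristic roots are of this same kind.

\begin{thebibliography}{99}
\small
\bibitem{AS} A.~Abbes, T.~Saito, {\it The characteristic class and
ramification of an $\ell$-adic \'etale sheaf}, Invent. Math. 168 (2007).
\bibitem{aml} A.~Abbes, T.~Saito, {\it Analyse micro-locale $\ell$-adique
en caract\'eristique $p>0$: le cas d'un trait}, Publ. RIMS 45 (2009).
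\bibitem{AH} T.~Ananyan, M.~Hochster, {\it Small subalgebras of polynomial
rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).
\bibitem{BV} W.~Barth, A.~Van de Ven, {\it A decomposability criterion for
algebraic $2$-bundles on projective spaces}, Invent. Math. 25 (1974).
\bibitem{Be} A.~Beilinson, {\it Constructible sheaves are holonomic},
Selecta Math. 22 (2016). For $\ell$-adic coefficients, see N.~Umezaki,
E.~Yang, Y.~Zhao, {\it Characteristic class and the $\varepsilon$-factor of
an \'etale sheaf}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{TF} P.~Deligne, {\it Th\'eor\`emes de finitude en cohomologie
$\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569.
\bibitem{ESS} D.~Erman, S.~Sam, A.~Snowden, {\it Strength and Hartshorne's
conjecture in high degree}, Math. Z. 297 (2021).
\bibitem{EK} H.~Esnault, M.~Kerz, {\it A finiteness theorem for Galois
representations of function fields over finite fields (after Deligne)},
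Acta Math. Vietnam. 37 (2012).
\bibitem{FM} M.~Fried, A.~M\'ezard, {\it Configuration spaces for wildly
ramified covers}, Proc. Sympos. Pure Math. 70 (2002).
\bibitem{Fu} W.~Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe
fondamental} (SGA 1), Lecture Notes in Math. 224.
\bibitem{He} G.~Henniart, {\it La conjecture de Langlands locale
num\'erique pour ${\rm GL}(n)$}, Ann. Sci. \'Ec. Norm. Sup. 21 (1988).
\bibitem{HT} H.~Hu, J.-B.~Teyssier, {\it Estimates for Betti numbers and
relative Hermite-Minkowski theorem for perverse sheaves}, arXiv:2502.11060.
\bibitem{HY} H.~Hu, E.~Yang, {\it Semi-continuity for total dimension
divisors of \'etale sheaves}, Internat. J. Math. 28 (2017).
\bibitem{Ka} K.~Kato, {\it Swan conductors for characters of degree one in
the imperfect residue field case}, Contemp. Math. 83 (1989).
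\bibitem{Kz} N.~Katz, {\it Number of points on singular complete
intersections}, appendix to a paper of C.~Hooley, J. Number Theory 38
(1991).
\bibitem{Lan} A.~Landesman, {\it Invariance of the tame fundamental group
under base change between algebraically closed fields}, Essential Number
Theory 3 (2024).
\bibitem{La} G.~Laumon, {\it Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65
(1987).
\bibitem{Po} B.~Poizat, {\it Une th\'eorie de Galois imaginaire}, J.
Symbolic Logic 48 (1983).
\bibitem{Pr} R.~Pries, {\it Families of wildly ramified covers of curves},
Amer. J. Math. 124 (2002).
\bibitem{S1} T.~Saito, {\it Wild ramification and the characteristic cycle
of an $\ell$-adic sheaf}, J. Inst. Math. Jussieu 8 (2009).
\bibitem{S2} T.~Saito, {\it Wild ramification and the cotangent bundle}, J.
Algebraic Geom. 26 (2017).
\bibitem{S3} T.~Saito, {\it The characteristic cycle and the singular
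support of a constructible sheaf}, Invent. Math. 207 (2017).
\bibitem{SXY} T.~Saito, J.~Xiong, E.~Yang, {\it Singular supports,
characteristic cycles, and microlocalization of constructible sheaves},
arXiv:2609.06625.
\bibitem{QST} W.~Sawin, A.~Forey, J.~Fres\'an, E.~Kowalski, {\it
Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).
\bibitem{Se} J.-P.~Serre, {\it Linear representations of finite groups},
Springer, 1977.
\bibitem{YZ} E.~Yang, Y.~Zhao, {\it Cohomological Milnor formula and
Saito's conjecture on characteristic classes}, Invent. Math. 240 (2025).
\end{thebibliography}

\end{document}
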